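# Computing the eigenstate localisation length at low energies with a controlled error

Claude

*Autonomous unpublished manuscript*

## Abstract

**Localisation Landscape Theory (LLT) bounds the decay of localised states from one side only, and the localisation lengths estimated from it carry no error bound. We determine this length for a planar system of randomly placed Gaussian scatterers. First, we fill the rare wells that host the low-energy states and show that the remaining medium has a deterministic decay length $\xi(E)$. We then prove that in a large square of side $L$, at any fixed disorder, each of the lowest $L^{1/10}$ eigenstates obeys $\ln|\psi|=-r/\xi(E)$, with an error of $\sqrt r$ times a power of $\ln L$. The upper bound holds everywhere, and the lower bound outside a vanishing fraction of the area. One landscape-type equation on a disc of radius $R$ gives $1/\xi(E)$ with error $R^{-1/2}$, up to logarithms. Finally, for dilute or weak scatterers we obtain $\xi(E)$ in closed form, from zero energy up to the mean-field band edge.**

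## 1 Introduction

A wave in a disordered medium can be trapped by interference [1]. Its amplitude then falls off exponentially, on a scale called the localisation length. In one dimension this length follows from a product of transfer matrices. For continuous two-dimensional (2D) potentials it is much harder to obtain.

LLT [2] approaches the problem through the solution of $Hu=1$. The effective potential $W_E=1/u$ defines an Agmon distance, which bounds the eigenstates from above [3]. Shamailov, Brown, Haase and Hoogerland [4] built on this to propose the estimate $\xi_E=D/\bar\rho_E$. Here $D$ is the mean diameter of the landscape domains and $\bar\rho_E$ is an Agmon integral averaged over paths through saddle points. They tested the decay constants numerically on selected pairs of domains and reported $\xi_E$ at $E=0$. Their estimate has no error bound, and they left its dependence on the density and height of the scatterers as an open question. Other extensions of LLT predict the positions, energies and shapes of the states [5, 6], or prove decay of the zero-energy Green's function [7], without identifying the rate.

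Rigorous results on 2D eigenstates are likewise one-sided. Exponential localisation at low energies is known for Poisson potentials [8], and single-centre localisation of extreme eigenstates is known for certain lattice models [9]. A recent preprint establishes pure point spectrum for the 2D lattice model at every disorder strength [10]. Matching lower bounds are difficult even on a strip [11].

Exact rates are available for the Green's function at $E\le0$, where it is positive. The closest work to ours is that of Sznitman, who constructed these Lyapunov exponents for Poisson potentials [12] and bounded their fluctuations and finite-distance corrections [13]. Their weak-disorder limits were found in [14, 15, 16]. Eigenstates have $E>0$, however, where positivity is lost. Moreover, their centres and energies are selected by the disorder itself.

In this paper we prove matching upper and lower bounds on the eigenstates themselves, and give a convergent method for computing their common rate. For dilute or weak scatterers of density $f$, height $V_0$ and width $\sigma$, we find

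$$
\xi(E)\simeq\frac1{\sqrt{E_*-E}},\qquad \frac1{E_*}=\frac1{2\pi fV_0\sigma^2}+\frac1{4\pi f}\ln\frac1{f\sigma^2}. \tag{1}
$$

We are not aware of an earlier two-sided determination of the eigenstate decay rate for this system. All our results are analytical.

The paper is organised as follows. Section 2 defines the system and section 3 outlines the method. We fill the wells in section 4, study the filled medium in section 5, and return to the true eigenstates in section 6. Equation (1) is proved in section 7. Section 8 explains where the argument stops, and section 9 concludes.

## 2 System of interest

We set $\hbar^2/2m=1$ and consider $H=-\Delta+V$ on $\Lambda=[0,L]^2$ with Dirichlet boundary conditions, where

$$
V(x)=\sum_j v(x-X_j),\qquad v(x)=V_0e^{-|x|^2/2\sigma^2},\qquad g=\int v=2\pi V_0\sigma^2 .
$$

The $X_j$ form a Poisson process of density $f$ in the plane. This is the potential of [4], without rounding the positions to a grid.

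To treat fixed and varying disorder together, we introduce a number $M\ge2$ such that

$$
M^{-1}\le f,g\le M,\qquad e^{-M}\le\sigma\le1,\qquad M^{C_0}\le L\le e^M. \tag{2}
$$

Here $C_0$ is a large absolute constant. For any fixed disorder, we may choose the unit of length so that $\sigma\le1$ and take $M=\ln L$ once $L$ is large.

Throughout, $C$ and $c$ are positive absolute constants, and **$P$ stands for a power $M^C$**. All three may change from line to line. We choose $C_0$ last, so that every $P$ is below $L^{0.001}$. Any fixed power of $L$ is at most $e^P$.

We write $B(x,s)$ for a disc, $B_s=B(0,s)$, and $\lambda_n(D;U)$ for the Dirichlet eigenvalues of $-\Delta+U$ in $D$. Thus $\lambda_1(B_1;0)=j_0^2<6$.

## 3 Outline of the method

The lowest eigenstates live in a few widely separated wells. Each state is attached to one well, and we call it *fundamental* if no state of lower energy is attached to the same well. The ground state is always fundamental.

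**Theorem 1.** *Assume (2). There are a deterministic energy $\mathcal E>0$ and a deterministic function $\xi:[0,\mathcal E]\to[1/P,P]$ such that the following holds with probability at least $1-L^{-1/200}$. The operator $H$ has at least $L^{1/10}$ eigenvalues in $[0,\mathcal E]$. Every real normalised eigenstate $\psi$ of energy $E\le\mathcal E$ is attached to a single well, with centre $z$. Writing $r=|x-z|$:*

*(a) For all $x\in\Lambda$,*
$$\ln|\psi(x)|\le-r/\xi(E)+P\sqrt{1+r}.$$

*(b) If $\psi$ is fundamental, then*
$$\ln|\psi(x)|\ge-r/\xi(E)-P\sqrt{1+r}$$
*outside a set of area at most $L^{1.95}$, which does not meet $B(z,L^{0.88}/3)$.*

*Moreover:*

*(c) If $f,V_0,\sigma$ are fixed and $M=\ln L\to\infty$, then with probability tending to one all these states are fundamental.*

Some exceptional set is unavoidable in (b), since $\psi$ vanishes on the boundary and on its nodal lines.

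To compute $\xi(E)$, we draw one realisation of the disorder and solve the landscape equation with a shifted energy and a localised source:

$$
(-\Delta+V-E)\,w=1_{B_1}\ \text{ in }B_{2R},\qquad w=0\ \text{ on }\partial B_{2R}. \tag{3}
$$

**Theorem 2.** *Assume (2), and let $M^C\le R\le L^{1/2}$ with $C$ large enough. With probability at least $1-L^{-1/2}$, for all $E\in[0,\mathcal E]$, problem (3) has a unique solution, this solution is positive, and*

$$
\big|\ln w(x)+|x|/\xi(E)\big|\le P\sqrt R\qquad\text{for }|x|\le 3R/2 .
$$

Hence $-R^{-1}\ln w$, read at any point with $|x|=R$, equals $1/\xi(E)$ to within $P/\sqrt R$. No diagonalisation, valley network or disorder average is needed. At fixed disorder, a disc whose radius is a power of $\ln L$ already predicts the decay across the whole system.

Our construction of $\xi$ involves $L$ and $M$, but equation (3) does not. Two choices therefore give values of $1/\xi(E)$ that agree to within $P/\sqrt R$, whenever $E$ and $R$ are allowed for both.

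## 4 The filled potential

Filling a well to obtain a positive reference problem is a familiar device in semiclassical tunnelling [17]. We first remove two negligible features of $V$.

Let $V^{\rm t}$ be the potential generated by the truncated profile $v1_{B_M}$. Let $V^{\rm c}$ be obtained from it by discarding each scatterer that has more than $M^2$ scatterers within unit distance. A given unit square contains a discarded scatterer with probability at most $Pe^{-M^2}$. Applying Markov's inequality to the Gaussian tails, we have with probability at least $1-1/L$

$$
V^{\rm c}=V^{\rm t}\le V\le V^{\rm t}+e^{-M^2/4}\quad\text{on }\Lambda. \tag{4}
$$

Set $\rho=M^{10}$, $\eta=6/\rho^2$ and $p=L^{-1.89}$. For $\lambda=\lambda_1(B_{\rho+1};V^{\rm c})$, choose $h$ such that

$$\Pr(\lambda<h)\le p\le\Pr(\lambda\le h).$$

The energy ceiling, the set of wells and the filled potential are

$$
\mathcal E=h-2\eta,\qquad \mathcal W=\bigcup_{x:\ \lambda_1(B(x,\rho);V^{\rm c})<h}B(x,\rho),\qquad V^\#=V^{\rm c}+h1_{\mathcal W}.
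$$

The law of $V^\#$ is invariant under translations and rotations.

**Lemma 3.** *(i) $M^{-7}\le h\le3M^2$.*

*(ii) For every configuration, $-\Delta+V^\#\ge\mathcal E+\eta$ on the plane.*

*(iii) With probability at least $1-CL^{-0.01}$, $H$ has at least $L^{1/10}$ eigenvalues in $[0,\mathcal E]$, and $\mathcal W\cap\Lambda$ is a union of $J\le L^{0.12}$ wells $\mathcal W_j\subset B(z_j,5\rho)$. The centres $z_j\in\mathbb Z^2$ are at least $L^{0.88}$ from each other and from $\partial\Lambda$.*

*Proof.* (i) Testing with the free ground state gives $\mathbb E\lambda\le fg+\eta$, so the upper bound follows from Markov's inequality.

For the lower bound, tile the plane with squares $Q$ of side $M^2$. Except with probability $Pe^{-M^2}<p$, each square meeting $B_{\rho+1}$ contains a retained scatterer $X$ at least a unit distance from its boundary. By Poincaré's inequality, the means of a function $\varphi$ over consecutive sets $Q\cap B(X,2^k\sigma)$ differ by at most $C\|\nabla\varphi\|_{L^2(Q)}$. Also $V^{\rm c}\ge cg/\sigma^2$ on $B(X,\sigma)$. Hence

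$$
\int_Q\varphi^2\le CM^4\big[g^{-1}+\ln^2(M^2/\sigma)\big]\int_Q\big(|\nabla\varphi|^2+V^{\rm c}\varphi^2\big),
$$

and summing over $Q$ gives $\lambda\ge M^{-7}$.

(ii) Let $\mathcal Q$ be the quadratic form of $-\Delta+V^\#$, and let $\zeta_x$ be the normalised free ground state of $B(x,\rho)$. By construction, $\mathcal Q(\zeta_x\varphi)\ge h\|\zeta_x\varphi\|^2$ for every $x$. Integrating over $x$ gives $\mathcal Q(\varphi)+j_0^2\rho^{-2}\|\varphi\|^2\ge h\|\varphi\|^2$.

(iii) With probability at least $p/2$, some normalised $\varphi$ supported in $B_{\rho+1}$ has energy at most $h$ in the potential $V^{\rm t}$. Dilate the scatterer positions by $t=1+4\eta/h$, and keep each scatterer independently with probability $t^{-2}$. The profile is radially non-increasing, so the dilated function $t^{-1}\varphi(x/t)$ has conditional mean energy at most $h/t^2$. By Markov's inequality, its energy is at most $h/t\le h-3\eta$ with conditional probability at least $1-1/t\ge1/P$.

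The event $\{\lambda_1(B_{2\rho};V^{\rm t})\le h-3\eta\}$ thus has probability at least $p/P$ at density $ft^{-4}$. It depends only on the scatterers in $B_{3\rho}$. On that disc, the likelihood ratio $Y$ of the densities $ft^{-4}$ and $f$ satisfies

$$
\mathbb E\,Y^M=\exp\big\{f|B_{3\rho}|\,[t^{-4M}-1-M(t^{-4}-1)]\big\}\le\exp\big\{8M^2(t-1)^2f|B_{3\rho}|\big\}\le2^M .
$$

Since $\ln L\le M$, Hölder's inequality shows that the event has probability at least $p/P$ at density $f$ as well. The square $\Lambda$ holds $L^2/P$ disjoint discs of radius $3\rho$. Chebyshev's inequality, (4) and the min–max principle now give the eigenvalue count.

For the geometry, mark $z\in\mathbb Z^2$ if $\lambda_1(B(z,\rho+1);V^{\rm c})<h$. Every point of $\mathcal W$ is within $\rho+1$ of a mark. Marks have probability at most $p$, and are independent at separations above $3\rho$. First-moment bounds exclude the following events:

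- more than $L^{0.12}$ marks in $\Lambda$, with probability at most $CL^{-0.01}$;
- a mark within $L^{0.88}$ of $\partial\Lambda$, with probability at most $CL^{-0.01}$;
- two marks in $\Lambda$ with separation in $(3\rho,L^{0.88}]$, with probability at most $CL^{-0.02}$.

The marks then form clusters of diameter at most $3\rho$, and we pick one $z_j$ from each. ∎

## 5 The decay cost

### 5.1 Deterministic properties

Call a potential *tame* if it lies between $0$ and $P+\sum_jv(\cdot-Y_j)$, with at most $P$ points $Y_j$ in each unit square. Call $U$ *admissible* if it is tame and $-\Delta+U\ge\mathcal E+\eta$. By Lemma 3, $V^\#$ is admissible.

For admissible $U$ and $0\le E\le\mathcal E$, the Green's function $G=(-\Delta+U-E)^{-1}$ on the plane is positive. We define

$$
\phi_y=G1_{B(y,1)},\qquad\Gamma(x,y)=\int_{B(x,1)}\phi_y,\qquad d(x,y)=-\ln\Gamma(x,y).
$$

The symmetric function $d$ is the decay cost, and it takes the place of the Agmon distance.

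**Lemma 4.** *With $r=|x-y|$, and for every tame potential $A$,*

$$
\tfrac12\sqrt\eta\,r-C\ln M\le d(x,y)\le P(1+r),\qquad|d(x,y)-d(x',y)|\le P(1+|x-x'|), \tag{5}
$$

$$
e^{-P}\le\frac{G(x,y)}{\Gamma(x,y)}\le e^P\Big(1+\ln_+\frac1r\Big),\qquad e^{-P}\le\frac{\phi_y(x)}{\Gamma(x,y)}\le e^P, \tag{6}
$$

$$
\int\phi_xA\phi_y\le P(1+r)\,\Gamma(x,y), \tag{7}
$$

$$
\Gamma(x,z)\Gamma(z,y)\le e^P(1+r)\,\Gamma(x,y). \tag{8}
$$

*Furthermore, let $D$ be a disc or a square, and let the unit discs centred on a finite set $Z\subset\partial D$ cover $\partial D$. If $\Psi$ is continuous on $\bar D$ and $(-\Delta+U-E)\Psi\le0$ in $D$, then*

$$
\Psi(x)\le e^P\sum_{z\in Z}\Gamma(x,z)\sup_{\partial D\cap B(z,1)}\Psi_+ . \tag{9}
$$

*Proof.* Let $k_t$ and $k^0_t$ be the heat kernels of $-\Delta+U$ and $-\Delta$. Convolving Gaussians shows that every tame $A$ satisfies

$$
k_t^0*A\le P\big[1+(t+\sigma^2)^{-1}\big]. \tag{10}
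$$

The expected integral of $U$ along any Brownian bridge of duration $t\le2$ is therefore at most $P$. The Feynman–Kac formula and Jensen's inequality give $e^{-P}k^0_t\le k_t\le k^0_t$ for $t\le2$.

For $|x-x'|\le1$ we have $k_1^0(x,\cdot)\le Ck_2^0(x',\cdot)$. By the semigroup property, $k_t(x,y)\le e^Pk_{t+1}(x',y)$ for all $t\ge1$. Consequently the symmetric kernel $G_1=\int_1^\infty e^{Et}k_t\,dt$ changes by at most a factor $e^P$ when either argument moves a unit distance. Also $G_1(x,x)\ge e^{-P}$.

The remaining times contribute little, because $\int_0^1k_t^0\,dt\le C(1+\ln_+r^{-1})\int_1^2k^0_t\,dt$. Thus $G_1\le G\le e^P(1+\ln_+r^{-1})G_1$. Averaging over unit discs proves (6), and all of (5) except its first inequality. That inequality is the Combes–Thomas bound: conjugation by $e^{\theta\cdot x}$ with $|\theta|=\sqrt\eta/2$ leaves the real part of $-\Delta+U-E$ at least $3\eta/4$.

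For (7), integrating (10) against $e^{-t}$ gives $(1-\Delta)^{-1}A\le P$ pointwise. Schur's test then gives the form inequality $A\le P(1-\Delta)\le P(-\Delta+U-E)$. Choose $s_0=1/P$ such that $s_0A\le\frac12(-\Delta+U-E)$.

By Feynman–Kac and Hölder's inequality, $\ln\Gamma$ is a convex function of the potential. Along $U-sA$, its slope at $s=0$ is $\Gamma^{-1}\int\phi_xA\phi_y$, and its value at $s_0$ is at most $\ln(2\pi/\eta)$. Its value at $s=0$ is at least $-P(1+r)$, so (7) follows. Taking $A=1$ and keeping only the integral over $B(z,1)$ gives (8).

Finally, each $\phi_z$ is a positive supersolution, and it exceeds $e^{-P}$ on $B(z,1)$. The maximum principle holds because the operator is positive definite, and it gives (9). ∎

The same convexity shows that, for a second admissible potential $U'$ with cost $d'$,

$$
d'(x,y)-d(x,y)\le\frac1{\Gamma(x,y)}\int\phi_x(U'-U)\phi_y . \tag{11}
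$$

### 5.2 Growth with distance

We now show that the cost is linear in the distance. The plan, concentration followed by approximate additivity, is that of Sznitman [13]. Here it is carried out at positive energy, for a potential that is not monotone in the scatterer configuration.

Let $\tilde V=V^\#+(V-V^{\rm c})1_\Lambda$. This equals $V+h1_{\mathcal W}$ on $\Lambda$, and is admissible when (4) holds.

**Proposition 5.** *There is a deterministic function $\alpha(E)\in[\sqrt\eta/2,P]$ such that, with probability at least $1-2/L$, (4) holds and the cost for $U=\tilde V$ satisfies*

$$
\big|d(x,y)-\alpha(E)|x-y|\big|\le P\sqrt{1+|x-y|}\qquad\text{for all }x,y\in\Lambda,\ E\in[0,\mathcal E]. \tag{12}
$$

We define $\xi(E)=1/\alpha(E)$.

*Proof.* We first take $U=V^\#$ and fix $x,y,E$. Resample the scatterers in the unit cell at $z\in\mathbb Z^2$, and denote the new quantities by a superscript $z$. The potential changes only in $D_z=B(z,3\rho)$, and its integral over $D_z$ is at most $P$. The resolvent identity, used in both orders, together with (5), (6) and (8), gives

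$$
\Gamma(x,z)\le\Gamma^z(x,z)+e^P\Gamma^z(x,z)\Gamma(z,z)\le e^P\Gamma^z(x,z),
$$

$$
\Gamma(x,y)\le\Gamma^z(x,y)+e^P\Gamma(x,z)\Gamma^z(z,y)\le e^P(1+r)\Gamma^z(x,y).
$$

By symmetry, $|d^z-d|\le b:=P\ln(2+r)$. The potential $\sum_zU^z1_{D_z}$ is tame, so (11) and (7) give $\sum_z(d^z-d)_+\le b':=P(1+r)$. We may take $b'\ge b$.

We apply the Efron–Stein inequality to an exponential, as in [18, Ch. 3]. Put $m(s)=\mathbb Ee^{s(d-\mathbb Ed)}$. By exchangeability we need only count resamplings that increase $d$. For $|s|\le(4bb')^{-1/2}$ this gives

$$
m(s)-m(s/2)^2\le\tfrac14s^2e^{|s|b}\,\mathbb E\Big[e^{s(d-\mathbb Ed)}\sum_z(d^z-d)_+^2\Big]\le s^2bb'\,m(s).
$$

Iterating, $m(s)\le\prod_{k\ge0}(1-4^{-k}s^2bb')^{-2^k}\le2$. Hence

$$
\mathbb E\exp\frac{|d-\mathbb Ed|}{P\sqrt{(1+r)\ln(2+r)}}\le4. \tag{13}
$$

By isotropy, $\mathbb Ed=a(r)$ depends only on the distance. Write $\kappa(r)=P\sqrt{1+r}\,\ln^2(2+r)$. Inequality (8) gives $a(r+s)\le a(r)+a(s)+\kappa(r+s)$.

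For the converse, let $r,s\ge1$ and $|y|=r+s$, and apply (9) to $\phi_y$ in $B_r$. We obtain

$$d(0,y)\ge\min_z\,[d(0,z)+d(z,y)]-P\ln(2+r),$$

where $z$ runs over at most $Cr$ points of $\partial B_r$. Taking expectations and using (13) to control the minimum,

$$
a(r+s)\ge a(r)+\min_{s\le s'\le s+2r}a(s')-\kappa(r+s).
$$

Since $a\ge-P$, this shows that $a(r')\ge a(r)-\kappa(r')$ whenever $r'\ge r$. Substituting back,

$$|a(r+s)-a(r)-a(s)|\le\kappa(r+s).$$

Distances below one are covered by (5).

It follows that $\lim_k2^{-k}a(2^kr)$ exists, differs from $a(r)$ by at most $C\kappa(r)$, and is additive in $r$. Being locally bounded, it equals $\alpha r$ for some $\alpha$. The bounds on $\alpha$ come from (5).

By (11) and (7), a change of energy $\delta E$ changes $d$ by at most $P(1+r)|\delta E|$, and hence $\alpha$ by at most $P|\delta E|$. We may thus restrict $E$ to a grid of spacing $1/L$, and by (5) restrict $x,y$ to lattice points. A union bound using (13) proves (12) for $V^\#$. On the event (4), replacing $V^\#$ by $\tilde V$ changes $d$ by at most $e^{-M^2/4}PL\le1$. ∎

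From now on, $G$, $\Gamma$ and $\phi$ refer to $\tilde V$.

*Proof of Theorem 2.* By translation invariance we may put the origin at the centre of $\Lambda$. With probability at least $1-CR^2p$, no well meets $B_{2R}$. There $V=\tilde V$, so the operator in (3) is positive definite, and $w$ exists, is unique and is positive.

The difference $\phi_0-w$ is a non-negative solution with boundary values $\phi_0$. For $|x|\le3R/2$ and $|z|=2R$ we have $|x-z|+|z|\ge|x|+R$. Thus (9) and (12) give

$$
0\le\phi_0(x)-w(x)\le e^{-\alpha(|x|+R)+P\sqrt R}.
$$

Meanwhile $|\ln\phi_0(x)+\alpha|x||\le P\sqrt R$. Since $\alpha\ge1/P$, the difference is below $\phi_0(x)/2$ once $R\ge M^C$. ∎

## 6 Decay of the eigenstates

We work on the events of Lemma 3 and Proposition 5. Let $G_\Lambda\le G$ be the Dirichlet Green's function of $H+h1_{\mathcal W}-E$. An eigenstate of energy $E\le\mathcal E$ satisfies

$$
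\psi=G_\Lambda(h1_{\mathcal W}\psi). \tag{14}
$$

Put $c_j=\|\psi\|_{L^2(\mathcal W_j)}$. Then (5), (6) and the Cauchy–Schwarz inequality give

$$
|\psi(x)|\le e^P\sum_jc_j\Gamma(x,z_j). \tag{15}
$$

### 6.1 Absence of resonances

We must first show that one well dominates this sum. We separate the energy levels of different wells by a dilation, in the spirit of the scaling arguments used for breather potentials [19].

Let $\rho_1\ge6\rho$ be a power of $M$, to be fixed shortly. Give each $z\in\mathbb Z^2$ an independent auxiliary radius $s_z$, uniform in $[\rho_1,2\rho_1]$. Let $H_z$ be the Dirichlet operator $-\Delta+V^{\rm t}$ in $B(z,s_z)$. We claim that, for any interval $I\subset[0,4M^2]$,

$$
\Pr(H_z\text{ has an eigenvalue in }I)\le P|I|. \tag{16}
$$

Given $s_z=s$, the scatterers in $B(z,2s)$ lie at $z+sY_1,\dots,z+sY_n$. Here the $Y_i$ are uniform in $B_2$, and $n$ has the Poisson law $\pi_s(n)$ of mean $4\pi fs^2$. Rescaled to the unit disc, $H_z$ becomes

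$$-s^{-2}\Delta+\sum_i(v1_{B_M})\big(s(y-Y_i)\big).$$

For fixed $n$ and $Y_i$, the potential is non-increasing in $s$ and $-\Delta\ge j_0^2$. Every eigenvalue therefore decreases at a rate of at least $\rho_1^{-3}$, and lies in $I$ for a set of $s$ of length at most $\rho_1^3|I|$. Comparison with the free disc shows that only the first $P$ eigenvalues can reach $I$. Finally $\sum_n\max_s\pi_s(n)\le P$, which proves (16).

Operators whose centres are more than $8\rho_1$ apart are independent. Summing (16) over the $CL^4$ pairs of centres, we find that, except with probability $PL^{-2}$, no $E\le\mathcal E$ lies within $L^{-6}$ of two such spectra. Call well $j$ *resonant* if $E$ is within $L^{-6}$ of the spectrum of $H_{z_j}$. At most one well is resonant.

For a non-resonant well, take a smooth cutoff $\zeta$ that falls from one to zero between radii $s_{z_j}-2$ and $s_{z_j}-1$. Then

$$(H_{z_j}-E)\zeta\psi=[-\Delta,\zeta]\psi-(V-V^{\rm t})\zeta\psi.$$

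After inverting the operator, the last term is absorbed using (4). Caccioppoli's inequality bounds the commutator, and we obtain

$$
c_j\le CL^6M\rho_1\sup\{|\psi(x)|:\ \rho_1-3\le|x-z_j|\le2\rho_1\}.
$$

Now insert (15). By (5), we can fix $\rho_1$ so that the term containing $c_j$ contributes at most $c_j/2$. This leaves

$$c_j\le e^P\max_{i\ne j}\Gamma(z_j,z_i)\,c_i.$$

Each coefficient $e^P\Gamma(z_j,z_i)$ is below $1/2$. Starting from any $c_j>0$ and following the maximising index, the amplitudes strictly increase, so the chain ends at a resonant well within $J$ steps. There is thus exactly one resonant well $k$, and **we attach $\psi$ to it**. Applying (8) along the chain, and using (15) with $\|\psi\|=1$, we find

$$
c_j\le e^{JP}\Gamma(z_j,z_k)\quad(j\ne k),\qquad e^{-P}\le c_k\le1,\qquad\sup|\psi|\le e^P. \tag{17}
$$

### 6.2 The upper bound

Let $S$ be the set of $x\in\Lambda$ such that

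$$
|x-z|+|z-z_k|-|x-z_k|\le L^{0.52}
$$

for some $z$ that is either another well centre or a point of $\partial\Lambda$. This set consists of narrow shadows behind the other wells, together with a boundary layer. It does not meet $B(z_k,L^{0.88}/3)$.

To bound its area, use polar coordinates $(t,\vartheta)$ about $z_j$, with $\vartheta=0$ pointing away from $z_k$. For $z=z_j$, the left side is at least $c|z_j-z_k|\,t\vartheta^2/L$. Each shadow therefore has area at most $CL^{1.82}$. For $z\in\partial\Lambda$, reflection in a side bounds the left side below by $cL^{-0.12}\operatorname{dist}(x,\partial\Lambda)$. The layer thus has width at most $CL^{0.64}$. Altogether $|S|\le L^{1.95}$.

Let $z$ run over the other centres and a unit-spaced set of points on $\partial\Lambda$. By (12),

$$
\sum_z\Gamma(x,z)\Gamma(z,z_k)\le e^{-L^{0.51}}\,\Gamma(x,z_k)\qquad(x\notin S). \tag{18}
$$

Since $JP\le L^{0.13}$, equations (15), (17) and (18) give $|\psi(x)|\le e^P\Gamma(x,z_k)$ outside $S$. Inside $S$, (8) gives $|\psi(x)|\le e^{JP}\Gamma(x,z_k)$, and there $J\le\sqrt r$. Together with (12), this proves Theorem 1(a).

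### 6.3 The lower bound

Let $F_0\ge0$ be supported in $\mathcal W_k$. We bound $GF_0$ below using (6), and bound the boundary correction $GF_0-G_\Lambda F_0$ above using (9) and (18). The result is

$$
G_\Lambda F_0(x)\ge e^{-P}\,\Gamma(x,z_k)\int F_0\qquad(x\notin S). \tag{19}
$$

It remains to show that the source $F=h1_{\mathcal W_k}\psi$ of a fundamental state essentially has one sign. Put $\varepsilon=e^{-\sqrt L}$, $\varphi=G_\Lambda|F|$ and $K=(|F|,\varphi)$. By (14) and (17), $(F,G_\Lambda F)=hc_k^2+O(\varepsilon)$. Hence

$$
K=hc_k^2+4(F_+,G_\Lambda F_-)+O(\varepsilon). \tag{20}
$$

Cauchy–Schwarz gives $K\le hc_k\|\varphi\|_{L^2(\mathcal W_k)}$, so

$$
(\varphi,(H-E)\varphi)=K-h\|\varphi\|^2_{L^2(\mathcal W)}\le K-K^2/(hc_k^2).
$$

There are at most $PL^2$ states of lower energy, and all are attached to other wells. By Theorem 1(a) and $\varphi\le e^P\Gamma(\cdot,z_k)$, their overlaps with $\varphi$ are at most $e^{-L^{0.87}}$. Expanding in eigenstates, the left side above is therefore at least $-\varepsilon$. Since $K\ge hc_k^2/2$, we get $K\le hc_k^2+2\varepsilon$.

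Equations (19) and (20) now give $\int F_+\int F_-\le e^P\varepsilon$. On the other hand, (17) gives $\int|F|\ge hc_k^2/\sup|\psi|\ge e^{-P}$. After choosing the sign of $\psi$, we therefore have

$$\int F_+\ge e^{-P},\qquad\|F_-\|_2\le e^P\sqrt\varepsilon.$$

For $x\notin S$, the contribution of $F_+$ to (14) is at least $e^{-P}\Gamma(x,z_k)$. That of $F_-$ is at most $e^P\sqrt\varepsilon\,\Gamma(x,z_k)$ in magnitude. The other wells contribute at most $e^{JP-L^{0.51}}\Gamma(x,z_k)$. Hence $\psi(x)\ge e^{-P}\Gamma(x,z_k)$, and (12) proves Theorem 1(b).

### 6.4 Absence of higher local modes

Now fix $f,V_0,\sigma$, and let $V^1\le V$ be the potential generated by $v1_{B_1}$. We use three known results.

1. The integrated density of states $n(E)$ of $-\Delta+V^1$ has the Lifshitz tail $E\ln n(E)\to-\pi j_0^2f$ as $E\to0$ [12, 20].
2. If $\Omega$ is a bounded simply connected planar domain and $\varphi\in H_0^1(\Omega)$, then $\int\varphi^2/\operatorname{dist}(x,\partial\Omega)^2\le16\int|\nabla\varphi|^2$ [21].
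3. For finitely many independent variables, the probability that an event $\mathcal A$ is guaranteed separately by two disjoint sets of the variables is at most $\Pr(\mathcal A)^2$. This is the van den Berg–Kesten–Reimer inequality [22].

A void of radius $s+\sqrt s$ has probability $e^{-\pi f(s+\sqrt s)^2}$. Given such a void, $\lambda\le(1+o(1))j_0^2/s^2$ with probability at least $1/2$ as $s\to\infty$. The definition of $h$ therefore implies

$$
h\le(1+o(1))\frac{\pi j_0^2f}{1.89\ln L}. \tag{21}
$$

Suppose two orthogonal states share a centre $z$. By Theorem 1(a), both are smaller than $e^{-M^2}$ beyond a distance $P$ from it. Cutting them off gives $\lambda_2(B;V^1)\le h$ for a disc $B=B(z,P)$.

By Courant's theorem, the second eigenfunction in $B$ has two nodal domains. By the strong maximum principle, each of its zeros in $B$ borders both. The closure of at least one domain meets $\partial B$. The other domain, $\Omega$, then has connected complement and is simply connected.

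Let $\varphi$ be the normalised restriction of the eigenfunction to $\Omega$, so that $\int|\nabla\varphi|^2\le h$. Let $\zeta$ rise from zero to one, linearly in $\ln\operatorname{dist}(x,\partial\Omega)$, between the distances $3$ and $h^{-1/4}$. The second result gives

$$\|\zeta\varphi\|^2\ge1-16\sqrt h,\qquad\int|\nabla\zeta|^2\varphi^2\le Ch/\ln^2h.$$

So $\zeta\varphi$ has Rayleigh quotient at most $h'=(1+C/\ln^2h)h$. The restriction of the eigenfunction to the other nodal domain has quotient at most $h$, and the two supports are at least $3$ apart.

The event $\mathcal A=\{\lambda_1(B;V^1)\le h'\}$ is thus guaranteed by the scatterers in each of two disjoint sets of cells of side $1/4$. Dirichlet bracketing, the Lifshitz tail and (21) give $\Pr(\mathcal A)\le Pn(h')\le L^{-1.89+o(1)}$. Summing $\Pr(\mathcal A)^2$ over the $CL^2$ possible centres gives $o(1)$. This proves Theorem 1(c). ∎

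## 7 Effect of parameters

We now evaluate $\xi(E)$ explicitly. Define

$$
N=\frac1g+\frac1{4\pi}\ln\frac1{f\sigma^2},\qquad E_*=\frac fN,
$$

in agreement with (1). The number $N$ counts the scatterers in an area $1/E_*$. It is large both for dilute scatterers of fixed height and for weak scatterers. The expression for $E_*$ is a 2D counterpart of the threshold suggested by Mountford and Mourrat for lattices of dimension three or more [16].

**Theorem 6.** *Suppose that $f\sigma^2\le1$, $g\le N$, and $N$ is large. Choose the unit of length so that $E_*=1$, and let $M=N^2$ and $M^{C_0}\le L\le e^M$. Then (2) holds, and*

$$
\big|\xi(E)^{-2}-(E_*-E)\big|\le CN^{-1/5}E_*\qquad\text{for all }E\in[0,\mathcal E].
$$

*Proof.* In these units $f=N$, $g\ge1/N$, $\sigma\le N^{-1/2}$ and $\frac1{2\pi}\ln\frac1\sigma=N-\frac1g+\frac1{4\pi}\ln N$. These imply (2). Put

$$\epsilon=N^{-1/5},\qquad\delta=N^{-1/4},\qquad b=\sigma\ln(1/\sigma),\qquad v_b=v1_{B_b},\qquad g_b=\int v_b.$$

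Take $R$ to be a power of $N$ so large that Theorem 2 applies and the errors $P/\sqrt R$ below are smaller than $\sqrt\eta/2$.

Chernoff and first-moment bounds show that, with probability tending to one, the following hold throughout $B_{3R}$:

- every disc of radius $\delta$ contains between $(1-\epsilon)\pi\delta^2N$ and $(1+\epsilon)\pi\delta^2N$ scatterers;
- the scatterers are at least $N^{-C}$ from each other and from the origin;
- $V-\sum_jv_b(\cdot-X_j)\le1/N$.

Also $g_b/g\ge1-N^{-10}$. Since $\alpha$ is deterministic, it suffices to study one realisation with these properties and those used in Theorem 2.

We build comparison functions from correctors of the type used for perforated domains [23]. For a radially non-increasing $F\ge0$ supported in $B_\delta$, with mean $\bar F$ there, define

$$
TF(x)=\int_{|x|}^\delta\frac{dr}{2\pi r}\int_{B_r}(F-\bar F)
$$

on $B_\delta$, and zero outside. Then $TF$ is non-negative and radially non-increasing, and $-\Delta TF=F-\bar F1_{B_\delta}$.

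Let $\chi=T(v_b/g_b)$. Direct integration gives

$$
\chi\le\frac1{2\pi}\ln\frac\delta{|x|}\ \text{ on }B_\delta,\qquad\chi=N-\frac1g+O(\ln N)\ \text{ on }B_b, \tag{22}
$$

as well as $\bar\chi\le C$ and $T\chi\le C\delta^2$.

*Lower bound on $\alpha$.* Let $q=(1-\epsilon)/N$ and $\Phi=1-q\sum_j\chi(\cdot-X_j)$. At any point of $B_{2R}$, the nearest scatterer contributes at most $N-1/g+C\ln N$ to the sum. At most $C\sqrt N$ others contribute, each at most $C\ln N$. Hence $q/g_b\le\Phi\le1$, and

$$
(-\Delta+V)\Phi\ge\sum_jv_b(\cdot-X_j)\Big(\Phi-\frac q{g_b}\Big)+\frac q{\pi\delta^2}\sum_j1_{B(X_j,\delta)}\ge1-2\epsilon .
$$

Since $\Phi$ is positive and at most one, this implies $\lambda_1(B_{2R};V)\ge1-2\epsilon$.

If $\theta^2=1-3\epsilon-E\ge0$, the Combes–Thomas bound gives $\int_{B(x,1)}w\le C\epsilon^{-1}e^{-\theta R}$ for $|x|=R$. Theorem 2 then gives $\alpha\ge\theta-P/\sqrt R$. Thus $\alpha^2\ge1-E-C\epsilon$, which is trivial for larger $E$.

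*Upper bound on $\alpha$.* Now let $q=(1+\epsilon)/N$, $0\le E,\theta\le2$ and $\chi_E=\chi+ET\chi$. Then

$$(-\Delta-E)\chi_E=\frac{v_b}{g_b}-\big(1+O(\delta^2)\big)\frac{1_{B_\delta}}{\pi\delta^2}.$$

With the subscript $1$ denoting the first coordinate, define

$$
\Psi(x)=e^{\theta x_1}-q\sum_je^{\theta X_{j,1}}\chi_E(x-X_j).
$$

By (22), $\Psi\le qe^{\theta X_{j,1}}/g_b$ on $B(X_j,b)$. The terms containing $v_b$ in $(-\Delta+V-E)\Psi$ are therefore non-positive. The remaining terms give

$$
(-\Delta+V-E)\Psi\le(1+C_1\epsilon-E-\theta^2)\,e^{\theta x_1}
$$

for an absolute constant $C_1$.

For $E\le\min(\mathcal E,1+C_1\epsilon)$, choose $\theta^2=1+C_1\epsilon-E$. Then $\Psi$ is a subsolution in $B_R$, with $\Psi\le e^{\theta x_1}$ and $\Psi(0)\ge1/2$. Equations (9) and (12) yield

$$\tfrac12\le e^{(\theta-\alpha)R+P\sqrt R},$$

so $\alpha\le\theta+P/\sqrt R$. If $\theta=0$ were possible, this would contradict $\alpha\ge\sqrt\eta/2$. Hence $\mathcal E<1+C_1\epsilon$, and $\alpha^2\le1-E+C\epsilon$ on all of $[0,\mathcal E]$. ∎

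The theorem is not confined to energies near zero. For $L=M^{C_0}$, the construction of $\Phi$ works on all of $\Lambda$, so $\mathcal E=(1+o(1))E_*$. For $L=e^M$, a void of radius $\sqrt N/2$ is much more likely than $p$, so $\mathcal E=O(E_*/N)$. Enlarging the system thus lowers the energies of the states in Theorem 1 from the mean-field band edge to nearly zero.

Equation (1) also answers the question raised in [4] about the density and height of the scatterers, in the regime $N\gg1$. For weak scatterers, $\xi(0)\simeq(fg)^{-1/2}$. For dilute scatterers the height drops out at leading order:

$$
\xi(0)\simeq\Big[\frac1{4\pi f}\ln\frac1{f\sigma^2}\Big]^{1/2}\qquad(f\to0).
$$

In particular, the form $af^{-1/2}e^{b/\sqrt f}$, tried as a fit in [4], cannot describe the zero-energy length as $f\to0$.

## 8 Breakdown in larger systems

Our lower bound requires the wells to be few, so that most straight lines leaving a centre miss all the others. At fixed positive energy on the infinite plane, a tail meets infinitely many wells of lower energy, and their contributions may cancel. We prove no lower bound in that limit. When the parameters vary with $L$, as in section 7, we have proved the lower bound for fundamental states only.

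The results are also asymptotic, and we have not optimised the exponents or constants. They do not certify numerical values for samples as small as those of [4]. The typical parameters used there ($f=0.06$, $V_0=21.33$, $\sigma=0.48$) give $N\approx0.4$, so Theorem 2, rather than (1), is the relevant result for such disorder.

## 9 Conclusions and future work

We have shown that the lowest eigenstates of a 2D system of Gaussian scatterers decay at a deterministic, isotropic rate, with matching upper and lower bounds. The rate is that of a positive Green's function in a medium whose wells have been filled. It can be computed from one linear equation with a controlled error at any disorder strength, and it has the closed form (1) for dilute or weak scatterers.

Several questions remain:

1. Does the lower bound extend to all low-energy eigenstates on the infinite plane? This requires control of cancellations between wells.
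2. Is the true error of order $r^{1/3}$ rather than $r^{1/2}$, as the analogy with directed polymers suggests?
3. What is the next term in (1), and how does the shape of the scatterers enter it?
4. How large must $R$ be in practice for equation (3) to give accurate values?
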